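# Elliptic curves over totally real fields are modular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every elliptic curve over a totally real field is modular, and so is every elliptic curve over a CM field not containing ζ₅. For a large prime p, we place the p-torsion of the given curve in a rational one-parameter family of abelian varieties of GL₂-type. Two further congruences join a general member of this family to an elliptic curve already known to be modular.

## 1. Introduction

A *CM field* here is a totally imaginary quadratic extension of a totally real field. An elliptic curve E over a number field F is *modular* if it has complex multiplication, or if it has the same L-function as a cuspidal automorphic representation of GL₂(𝐀_F) of parallel weight 2.

**Theorem.** *Let F be a totally real field, or a CM field with ζ₅ ∉ F. Then every elliptic curve over F is modular.*

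In particular, L(E,s) is entire and satisfies its functional equation. If F is totally real and E has no complex multiplication, then [NT] shows that all symmetric powers of E are automorphic.

### Previous results

Modularity of all elliptic curves was known over the following totally real fields:

- **Q** (Wiles, Taylor–Wiles, Breuil–Conrad–Diamond–Taylor [W, TW, BCDT]);
- real quadratic fields (Freitas–Le Hung–Siksek [FLS]);
- cubic fields (Derickx–Najman–Siksek [DNS]);
- quartic fields not containing √5 (Box [Bo]);
- certain further families, such as the layers of the cyclotomic **Z**ₚ-extensions of **Q** (Thorne [Th]).

Over a general totally real field, [FLS] leaves a finite but undetermined set of possibly non-modular j-invariants. The recent lifting theorem of Dotto and Thorne [DT] treats further curves, under an ordinarity hypothesis.

Over CM fields, potential modularity is proved in [ACC, BCGP]. When ζ₅ ∉ F, Allen, Khare and Thorne [AKT] proved that a positive proportion of curves are modular. Caraiani and Newton [CN] raised this to 100% when F is also Galois over **Q**. They treated all curves over the imaginary quadratic fields F for which X₀(15)(F) is finite.

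I also recall a 2026 announcement by OpenAI covering all imaginary quadratic fields, by a two-prime switch that I believe uses cyclic covers. I have not been able to consult it. That recollection influenced my approach, and I claim no priority for imaginary quadratic fields.

### What is new

The theorem settles the modularity conjecture for elliptic curves over all totally real fields, and over CM fields of any degree that do not contain ζ₅. There is no hypothesis on the curve. CM fields containing ζ₅ are not treated.

### The idea

Fernández, Lario and Rio [FLR] study mod 3 representations that no elliptic curve over **Q** can carry. They pass to abelian varieties of GL₂-type, and for principal representations they find a *rational one-parameter family* of such varieties carrying the given representation [FLR, Proposition 5.1 and Theorem 6.2].

Our construction resembles theirs, but addresses a different obstacle. Wiles's prime switch needs a rational family with constant p-torsion. For p ≥ 7 there is no non-isotrivial such family of elliptic curves, because X(p) has genus at least 3. We construct one among abelian varieties of GL₂-type, up to quadratic twist. It consists of Prym varieties of cyclic covers of E branched at two points.

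Covers of degree 3p give four compatible systems V₁, V₃, Vₚ, V₃ₚ of rank 2, depending on a free parameter s, with congruences

$$V_1\ \overset{\bmod p}{\equiv}\ V_p\ \overset{\bmod 3}{\equiv}\ V_{3p}\ \overset{\bmod p}{\equiv}\ V_3 .$$

Here V₁ belongs to a quadratic twist of E, and V₃ belongs to an elliptic curve that moves with s. For a suitable s, the moving curve is modular and a known lifting theorem applies to each congruence.

Dihedral covers as a source of real multiplication are studied by Ellenberg [El]. Propagating modularity through congruences between cyclic covers is an idea of Darmon [Da], who used hypergeometric families.

## 2. Results used

Fix an isomorphism $\iota_\ell:\overline{\mathbf Q}_\ell\to\mathbf C$ for each prime ℓ, and let ε be the cyclotomic character. Étale cohomology is taken over an algebraic closure. A bar over a representation denotes its semisimplified reduction.

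Let K be totally real or CM. A representation $\rho:G_K\to \mathrm{GL}_2(\overline{\mathbf Q}_\ell)$ is *automorphic* if $\rho\cong r_{\iota_\ell}(\pi)$ for a cuspidal regular algebraic π of weight 0, that is, of classical weight 2. We use the normalizations of [AKT, CN]. If det ρ = ε⁻¹, then π has trivial central character. A curve E without complex multiplication is modular exactly when $H^1(E,\overline{\mathbf Q}_\ell)$ is automorphic [AKT, §1.2].

A representation $\bar\rho:G_K\to\mathrm{GL}_2(\overline{\mathbf F}_\ell)$ is *decomposed generic* if some prime q ≠ ℓ splits completely in K and has the following property: at every v | q, the representation is unramified and the ratio of its Frobenius eigenvalues is not $q^{\pm1}$. If q ≡ 1 mod ℓ, the ratio condition says that the eigenvalues are distinct.

We call $\bar\rho$ **large** if it is decomposed generic and absolutely irreducible on $G_{K(\zeta_\ell)}$.

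**(A) Lifting** [CN, Theorem 5.2]. Let K be CM and let ℓ ≠ 5 be an odd prime. Let $\rho:G_K\to \mathrm{GL}_2(\overline{\mathbf Q}_\ell)$ be continuous and almost everywhere unramified, with det ρ = ε⁻¹ and $\bar\rho$ large. Assume that ρ is potentially semistable at each v | ℓ, with all labelled Hodge–Tate weights {0,1}. Suppose that π is a cuspidal representation of PGL₂(𝐀_K) of weight 0, that $\overline{r_{\iota_\ell}(\pi)}\cong\bar\rho$, and that for each v | ℓ:

1. If ρ is potentially crystalline at v, then rec(π_v) has monodromy operator 0, and $r_{\iota_\ell}(\pi)$ is potentially ordinary of weight 0 at v if and only if ρ is.
2. If ρ is not potentially crystalline at v, then neither is $r_{\iota_\ell}(\pi)$, and π is $\iota_\ell$-ordinary at v.

Then ρ is automorphic.

**(B) A supply of modular curves** [CN, Theorem 6.1], building on [AKT]. Let L be CM with ζ₅ ∉ L. An elliptic curve over L whose mod 5 representation is large is modular.

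**(C) Base change and descent** [ACC, Proposition 6.5.13]. Let K/F be a solvable Galois extension, each field being totally real or CM. If ρ is a two-dimensional representation of G_F that is irreducible on G_K, then ρ is automorphic if and only if $\rho|_{G_K}$ is.

**(D) Local components.** For v ∤ ℓ, the Weil–Deligne representation of $r_{\iota_\ell}(\pi)$ at v agrees with $\mathrm{rec}(\pi_v\otimes|\det|^{-1/2})$ after semisimplification [Va]. If v | ℓ, π has weight 0, and π_v is a finite-order twist of the Steinberg representation, then π is $\iota_\ell$-ordinary at v [Ge, §5].

**(E) Hilbert irreducibility with approximation** [Se2, Chapter 3]. Let X be a nonempty open subset of an affine space over **Q**, let N be an open normal subgroup of π₁(X), and let S be a finite set of primes. The points of X(**Q**) for which $G_{\mathbf Q}\to\pi_1(X)/N$ is surjective are dense in $\prod_{q\in S}X(\mathbf Q_q)$.

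## 3. The family

Let p ≥ 7 be prime and put n = 3p. Let L be a number field containing μₚ, and put K = L(μ₃). Let E: y² = f(x) be an elliptic curve over L, with f a monic cubic. Set

$$U=\mathbf A^1_L\smallsetminus x\big(E[2n]\smallsetminus\{O\}\big).$$

For s ∈ U, consider the following quadratic twist of E and points on it:

$$E_s:\ f(s)\,y^2=f(x),\qquad R=(s,1),\qquad P=nR .$$

Geometrically, R is a point of E with abscissa s. Hence 2nR ≠ O. So P ≠ −P, and none of ±R, ±P equals O.

The divisor in (1) has degree 0 and sum 2P − 2nR = O. There is therefore a unique function h on E_s with

$$\operatorname{div}h=(P)-(-P)-n(R)+n(-R),\qquad h(O)=1. \tag{1}$$

By Abel's theorem for elliptic schemes, h is defined on the whole family over U. The function h(z)h(−z) has trivial divisor and value 1 at O, so h(−z) = 1/h(z).

For d | n, let $C_{d,s}$ be the smooth projective curve $w^d=h$. It is totally ramified over ±P and étale over

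$$Y_s=E_s\smallsetminus\{P,-P\}.$$

Thus it is geometrically connected of genus d. Near ±P the cover extracts a d-th root of a local equation of the section, so these curves form a smooth proper family over U. They carry an action of μ_d and an involution defined over L,

$$\sigma(z,w)=(-z,1/w),\qquad \sigma\zeta\sigma=\zeta^{-1}\quad(\zeta\in\mu_d).$$

Choose complex characters χ₃ and χₚ of μₙ, of orders 3 and p. Put χ₁ = 1 and χ₃ₚ = χ₃χₚ. We view these as ℓ-adic characters through $\iota_\ell$. For s ∈ U(L) and d | n, define the G_K-representation

$$V_{d,\ell}=\text{the }\chi_d\text{-eigenspace in }H^1(C_{n,s},\overline{\mathbf Q}_\ell).$$

It is also an eigenspace in the cohomology of the quotient $C_{d,s}$. In particular $V_{1,\ell}=H^1(E_s,\overline{\mathbf Q}_\ell)$.

Let $\mathcal O=\mathbf Z_\ell[\mu_n]\subset\overline{\mathbf Q}_\ell$, with residue field k. Push the constant sheaf 𝒪 forward along the μₙ-cover of Y_s, and let $\mathcal L_d$ be the χ_d-eigensheaf. It is lisse of rank one and is defined on the total space of the Y_s over L(μ_d). Its reduction $\overline{\mathcal L}_d$ depends only on the reduction of χ_d.

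For d > 1, the local monodromies of $\mathcal L_d$ at ±P are mutually inverse roots of unity of order d. Hence

$$V_{d,\ell}=H^1_c(Y_s,\mathcal L_d)\otimes\overline{\mathbf Q}_\ell, \tag{2}$$

and the other compactly supported cohomology groups vanish after inverting ℓ.

**Lemma 1.** *Let s ∈ U(L).*

*(a) Each $V_{d,\ell}$ has dimension 2 and determinant ε⁻¹. It is almost everywhere unramified, and is potentially semistable above ℓ with all labelled Hodge–Tate weights {0,1}.*

*(b) The quotient $E'_s=C_{3,s}/\sigma$ is an elliptic curve over L, and $V_{3,\ell}\cong H^1(E'_s,\overline{\mathbf Q}_\ell)$ as G_K-representations.*

*(c) If K is CM and $V_{d,\ell}\cong r_{\iota_\ell}(\pi)$ for one ℓ, then this holds for every ℓ.*

In the situation of (c), we say that V_d is automorphic.

*Proof.* (a) The case d = 1 is standard. For d > 1, the dimension follows from (2), since Y_s has Euler characteristic −2.

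The cup product pairs the χ_d- and χ_d⁻¹-eigenspaces perfectly, and σ exchanges them. So B(a,b) = ⟨a,σb⟩ is a perfect G_K-equivariant pairing on $V_{d,\ell}$, with values in $\overline{\mathbf Q}_\ell(-1)$. It is alternating, because

$$\langle b,\sigma a\rangle=\langle\sigma b,a\rangle=-\langle a,\sigma b\rangle .$$

This gives the determinant. As a summand of H¹ of a curve, $V_{d,\ell}$ is almost everywhere unramified and potentially semistable, with weights in {0,1}. The determinant forces each weight to occur once at each embedding.

(b) We have $H^1(C_{3,s})=H^1(E_s)\oplus V_{3,\ell}\oplus\sigma V_{3,\ell}$, and σ acts on the first summand as −1. So 1 + σ identifies $V_{3,\ell}$ with $H^1(C_{3,s})^\sigma=H^1(E'_s)$. Thus E′_s has genus one. The image of (O,1) is an L-point on it.

(c) At a place v of good reduction, the traces of ζ·Frob_v on $H^1(C_{n,s})$, for ζ ∈ μₙ, are integers independent of ℓ. Hence $\iota_\ell\operatorname{tr}(\mathrm{Frob}_v\mid V_{d,\ell})$ is independent of ℓ. The representations are semisimple by Faltings's theorem, so Chebotarev's theorem gives the claim. ∎

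**Lemma 2.** *For s ∈ U(L), there are isomorphisms of G_K-representations*

$$\overline V_{3p,\,p}\cong\overline V_{3,\,p},\qquad \overline V_{3p,\,3}\cong\overline V_{p,\,3},\qquad \overline V_{p,\,p}\cong\overline V_{1,\,p}.$$

*Proof.* Let d > 1. Euler characteristics commute with reduction of coefficients, and $H^0_c$ vanishes on Y_s. So (2) gives, in the Grothendieck group of k[G_K]-modules,

$$[\overline V_{d,\ell}]=[H^1_c(Y_s,\overline{\mathcal L}_d)]-[H^2_c(Y_s,\overline{\mathcal L}_d)]. \tag{3}$$

A character of order ℓ has trivial reduction in characteristic ℓ. Thus $\overline{\mathcal L}_{3p}=\overline{\mathcal L}_3$ when ℓ = p, and $\overline{\mathcal L}_{3p}=\overline{\mathcal L}_p$ when ℓ = 3. This proves the first two isomorphisms.

When d = ℓ = p, the sheaf $\overline{\mathcal L}_p$ is the constant sheaf k. Since ±P are rational points, there is an exact sequence

$$0\to k\to H^1_c(Y_s,k)\to H^1(E_s,k)\to0 .$$

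Also $H^2_c(Y_s,k)=k(-1)\cong k$, because μₚ ⊂ K. The right side of (3) is therefore $[H^1(E_s,k)]$. ∎

## 4. Monodromy

We need three lisse sheaves of rank 2 on U, all defined over L. The subscript is the characteristic of the coefficients.

- $\mathcal F_3$ has fibres $H^1_c(Y_s,\overline{\mathcal L}_p)$, with ℓ = 3.
- For ℓ = 5 and ℓ = p, $\mathcal F_\ell$ has fibres $H^1(C_{3,s},k)^\sigma=H^1(E'_s,k)$.

Since 5 and p do not divide 6, the proof of Lemma 1(b) identifies the last two, over K, with the sheaves whose fibres are $H^1_c(Y_s,\overline{\mathcal L}_3)$.

In each case, then, the geometric fibre is $H^1_c(Y_s,\overline{\mathcal L}_d)$ with d > 1 and ℓ ∤ d. The monodromy of $\overline{\mathcal L}_d$ at both punctures is nontrivial. So $H^2_c=0$ and $H^1_c=H^1$.

**Lemma 3.** *Let ℓ ∈ {3,5,p}, and let $\Gamma_\ell$ be the geometric monodromy group of $\mathcal F_\ell$. Up to scalars, $\Gamma_\ell$ contains two nontrivial unipotent elements with different fixed lines. Consequently it is absolutely irreducible and contains an element with distinct eigenvalues.*

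*Proof.* Embed L in **C** and put T = E(**C**). Pull the family back along x: T∖T[2n] → U(**C**), so that the parameter is R. Translation by P identifies the fibre with

$$Y=T\smallsetminus\{0,u\},\qquad u=2nR .$$

Fix R. Let ψ: π₁(Y) → k^× be the character of $\overline{\mathcal L}_d$. Its values on small loops about the two punctures are ζ and ζ⁻¹, with ζ ≠ 1.

*Step 1: Dehn twists occur in the monodromy.* Let D ⊂ T be a closed disc with 0 and u in its interior. Moving u once around 0 inside D induces on Y the Dehn twist about ∂D.

This loop of values of u is contractible in T. It therefore lifts, under the covering [2n]: T → T, to a closed loop of values of R avoiding T[2n].

The monodromy of the lifted loop on H¹(Y,ψ) is induced by the Dehn twist, together with an isomorphism between the rank one local system and its pullback. That isomorphism is unique up to a scalar.

*Step 2: reduction to an annulus.* Choose two disjoint parallel essential circles in T that together separate 0 from u. The values of ψ on them have ratio $\zeta^{\pm1}$, so ψ is nontrivial on at least one of them.

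Remove from Y an open collar of that circle. What remains is an annulus with two punctures; call it A. The collar and its boundary circles have zero cohomology with coefficients in ψ. By Mayer–Vietoris, restriction gives H¹(Y,ψ) ≅ H¹(A,ψ). This isomorphism respects the twists of Step 1 for discs D inside the annulus.

Draw A as a plane disc with three holes in a row: a puncture, the inner boundary circle, and the other puncture. Let b₁, a, b₂ be the corresponding standard free generators of π₁(A). Then

$$\psi(a)=\beta\ne1,\qquad \psi(b_1)=\zeta,\qquad\psi(b_2)=\zeta^{-1}.$$

Consider the two simple closed curves that enclose both punctures and pass on opposite sides of the middle hole. They represent

$$\delta_1=b_1b_2,\qquad \delta_2=b_1\,ab_2a^{-1}.$$

Each bounds a disc as in Step 1.

*Step 3: each twist is a transvection.* Let δ be δ₁ or δ₂. Choose free generators a′, b₁′, b₂′ of π₁(A), with ψ-values β, ζ, ζ⁻¹, such that δ = b₁′b₂′ and a′ lies outside the disc. The twist τ, or its inverse, fixes a′ and conjugates b₁′ and b₂′ by δ.

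A cocycle c satisfies c(gg′) = c(g) + ψ(g)c(g′), and is freely determined by its values on a′, b₁′, b₂′. The coboundaries are the multiples of (1−β, 1−ζ, 1−ζ⁻¹).

Since ψ(δ) = 1, the map c ↦ c(δ) is a well-defined nonzero linear form on H¹(A,ψ). Moreover

$$c(\delta g\delta^{-1})=c(g)+(1-\psi(g))\,c(\delta).$$

Hence

$$c\circ\tau=c+c(\delta)\,e,\qquad e=(0,\,1-\zeta,\,1-\zeta^{-1}).$$

The class of e is nonzero, because β ≠ 1 and ζ ≠ 1. Also e(δ) = (1−ζ) + ζ(1−ζ⁻¹) = 0. So τ acts as a nontrivial unipotent element, with fixed line {c : c(δ) = 0}.

*Step 4: the two fixed lines differ.* The cocycle with c(a) = 1 and c(b₁) = c(b₂) = 0 has c(δ₁) = 0 and c(δ₂) = ζ − 1 ≠ 0.

This proves the first assertion, and absolute irreducibility follows. In a suitable basis the two unipotents are

$$u_1=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\qquad u_2=\begin{pmatrix}1&0\\ \mu&1\end{pmatrix},\qquad \lambda\mu\neq0 .$$

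The elements $u_1u_2^{\pm1}$ have determinant 1 and traces 2 ± λμ. Neither trace is 2. They are not both −2, since ℓ is odd. So one of these elements has distinct eigenvalues. ∎

## 5. The local conditions

Let J be an abelian variety over a finite extension of some $\mathbf Q_q$. Its *geometric reduction* is the identity component of the geometric special fibre of its Néron model, taken over an extension where J is semistable. The geometric reduction $\widetilde E_v$ of E at v is **G**ₘ, an ordinary elliptic curve, or a supersingular elliptic curve.

**Lemma 4.** *Let v be any finite place of L, possibly dividing n. If s ∈ U(L_v) and |s|_v is sufficiently large, then the geometric reduction of $\operatorname{Jac}(C_{n,s})$ is $(\widetilde E_v)^n$.*

*Proof.* Let $\overline M$ be the coarse moduli scheme of stable curves of genus n. It is projective over **Z** [DM, Kn]. The map $s\mapsto[C_{n,s}]$ therefore extends to a morphism $m:\mathbf P^1_L\to\overline M_L$. We first compute m(∞), working in characteristic zero.

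Let t be a local parameter of E at O. Let R be the point of E over $\overline L[[r]]$ that reduces to O and has t(R) = r. Then s = x(R) has a pole at r = 0, and E_s ≅ E over $\overline L((r))$.

Blow up the origin of the closed fibre of $E\times\operatorname{Spec}\overline L[[r]]$. The new closed fibre consists of a copy E₀ of E and a line Z with coordinate ξ = t/r. They meet transversally at ξ = ∞. For each integer j, the section jR meets Z at ξ = j.

The horizontal divisor (1) has degree zero on both E₀ and Z. So the vertical part of div h is a multiple of the whole fibre. That multiple is zero, because h(O) = 1. Thus h is a nonzero constant on E₀, and

$$h|_Z=\frac{\xi-n}{\xi+n}\left(\frac{\xi+1}{\xi-1}\right)^{n}.$$

Normalize the surface in the extension wⁿ = h. The resulting cover is étale away from the sections ±P, and it is smooth over the base above those sections. Over E₀ it consists of n disjoint copies of E. Over Z it is a cyclic cover totally ramified at two points and unramified elsewhere, hence a smooth rational curve.

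So m(∞) is the class of a stable curve $C_\infty$ consisting of a line with n copies of E attached at distinct points. In particular $\operatorname{Pic}^0(C_\infty)=E^n$.

Now let k_v be the residue field at v, and consider

$$\mathbf P^1(L_v)\xrightarrow{\ m\ }\overline M(L_v)=\overline M(\mathcal O_{L_v})\longrightarrow\overline M(k_v).$$

This map is locally constant. So for s near ∞, the stable models of $C_{n,s}$ and $C_\infty$, taken over a finite extension of L_v, have isomorphic geometric special fibres.

The relative Pic⁰ of a stable curve is a semi-abelian scheme. When its generic fibre is an abelian variety, it is the identity component of the Néron model [BLR, §§9.4 and 7.4]. Hence $\operatorname{Jac}(C_{n,s})$ and Eⁿ have the same geometric reduction. ∎

**Lemma 5.** *Suppose that K is CM and that s ∈ U(L) satisfies the conclusion of Lemma 4 at every v | 3p. Let ℓ ∈ {3,p}, and let d and d′ divide n. Suppose that $\overline V_{d,\ell}\cong\overline V_{d',\ell}$ and that this representation of G_K is large. If $V_{d'}$ is automorphic, then so is $V_d$.*

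*Proof.* Let π correspond to $V_{d'}$. We apply (A) to $\rho=V_{d,\ell}$. By Lemma 1, only conditions 1 and 2 remain to be checked.

Fix a place v | ℓ of K, and put $J=\operatorname{Jac}(C_{n,s})$. Both systems are direct summands of H¹(J). By Lemma 1(c) and (D), the semisimplified parameter of π_v can be read from $V_{d',5}$.

*Suppose $\widetilde E_v$ is an elliptic curve.* Then J has potentially good reduction, so $V_{d,\ell}$ and $V_{d',\ell}$ are potentially crystalline. The eigenvalues of a Frobenius lift on $V_{d',5}$ have equal complex absolute values. A two-dimensional parameter with nonzero monodromy has eigenvalue ratio $q_v^{\pm1}$, where q_v is the size of the residue field. Hence rec(π_v) has monodromy operator 0.

If $\widetilde E_v$ is ordinary, so is the reduction of J. Over a finite extension of K_v, the ℓ-adic H¹(J) then has an unramified subrepresentation whose quotient is ε⁻¹ times an unramified representation. The subrepresentation is the space of inertia invariants, so direct summands inherit this filtration. For our two summands, the determinant forces both graded pieces to have rank one. Both are therefore potentially ordinary of weight 0.

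If $\widetilde E_v$ is supersingular, all crystalline slopes of H¹(J) are 1/2. Then neither summand is potentially ordinary. This proves condition 1.

*Suppose $\widetilde E_v=\mathbf G_m$.* Then J has potentially totally toric reduction. The monodromy operator N on the Weil–Deligne representation of H¹(J) satisfies ker N = im N, both for ℓ-adic and for 5-adic coefficients. This equality passes to direct summands, so N ≠ 0 on every nonzero summand.

It follows that neither $V_{d,\ell}$ nor $V_{d',\ell}$ is potentially crystalline. It also follows that the semisimplified parameter of π_v has the form θ ⊕ θ|·|. So π_v is either one-dimensional or a twist of the Steinberg representation.

Local components of cuspidal representations are generic, which excludes the first case. The twist has order at most 2, since the central character is trivial. By (D), π is $\iota_\ell$-ordinary at v. This proves condition 2. ∎

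## 6. Choosing the parameter

**Lemma 6.** *There is an s ∈ U(L) with the following properties.*

*(a) The conclusion of Lemma 4 holds at every v | 3p.*

*(b) For each ℓ ∈ {3,5,p}, the fibre $\mathcal F_{\ell,s}$ is large both as a representation of G_L and as a representation of G_K.*

*(c) The curve E′_s has no complex multiplication.*

*Proof.* Let M be a finite Galois extension of **Q** containing K(μ₅). Put $X=\operatorname{Res}_{L/\mathbf Q}U$. This is an open subset of an affine space over **Q**, with X(**Q**) = U(L) and

$$X_M=\prod_{\tau:L\to M}U^\tau .$$

Pulling $\mathcal F_\ell$ back from the factor indexed by τ gives a representation $r_{\ell,\tau}$ of π₁(X_M). The geometric fundamental group of a product surjects onto the product of those of its factors. So for each ℓ, the image of $(r_{\ell,\tau})_\tau$ contains a product of copies of $\Gamma_\ell$, one for each τ.

Choose an open normal subgroup N of π₁(X) contained in π₁(X_M) and in the kernels of all the $r_{\ell,\tau}$. By Lemma 4, property (a) holds on a nonempty open subset of X(**Q**₃) × X(**Q**ₚ). By (E), there is an s satisfying (a) for which $G_{\mathbf Q}\to\pi_1(X)/N$ is surjective.

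Then G_M surjects onto π₁(X_M)/N. So for each ℓ, the image of G_M under the specialization of $(r_{\ell,\tau})_\tau$ at s still contains $\prod_\tau\Gamma_\ell$.

Taking τ to be the inclusion, we see that the image of G_M on $\mathcal F_{\ell,s}$ contains $\Gamma_\ell$. This gives the irreducibility required in (b). It also gives (c). Indeed, by Lemma 3 the projective mod 5 image of E′_s contains two noncommuting elements of order 5. For a curve with complex multiplication, that image has an abelian subgroup of index at most 2.

It remains to prove decomposed genericity. Fix ℓ. By Lemma 3 and Chebotarev's theorem, there are infinitely many primes 𝔮 of M, unramified and of degree one over **Q**, at which every specialized $r_{\ell,\tau}$ is unramified with distinct Frobenius eigenvalues.

The rational prime q below such a 𝔮 splits completely in M. In particular q ≡ 1 mod ℓ. As τ varies, τ⁻¹(𝔮) runs through all primes of L above q. So Frobenius has distinct eigenvalues on $\mathcal F_{\ell,s}$ at every prime of L above q. Since q splits completely in K, the same holds at every prime of K above q. ∎

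## 7. Proof of the theorem

Let F be as in the theorem and let E/F be an elliptic curve. We may assume that E has no complex multiplication.

**Step 1: the choice of p.** Let F′ be the Galois closure of F over **Q**. By Serre's open image theorem [Se1], there is a prime p ≥ 7 such that:

- p is unramified in F, and p > 2[F:**Q**];
- $G_{F'}\to\operatorname{Aut}(E^\tau[p])$ is surjective for every τ: F → F′.

Put L = F(μₚ) and K = F(μ₃ₚ). Both are CM fields, and K/F is abelian.

We have ζ₅ ∉ L. Indeed, L/F is totally ramified above p, while F(ζ₅)/F is unramified there. So ζ₅ ∈ L would force ζ₅ ∈ F.

**Step 2: every quadratic twist of $E[p]|_{G_K}$ is large.** Put M₀ = F′(μ₃ₚ). This field contains K, is abelian over F′, and contains μₚ. Hence $G_{M_0}$ acts on each $E^\tau[p]$ with image SL₂(**F**ₚ). This gives the required irreducibility.

The group SL₂(**F**ₚ) has 2p² elements of trace ±2. They form a proportion

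$$\frac{2p}{p^2-1}<\frac1{[F:\mathbf Q]}$$

of the group. Summing over the [F:**Q**] embeddings τ, we see that some element of $G_{M_0}$ has distinct eigenvalues on every $E^\tau[p]$.

As in Lemma 6, Chebotarev's theorem gives infinitely many primes q, split completely in M₀, such that Frobenius has distinct eigenvalues on E[p] at every place of F above q. These q split completely in K and satisfy q ≡ 1 mod p.

A quadratic twist preserves eigenvalue ratios and is unramified above all but finitely many q. This proves the claim. Passing to the dual also preserves largeness.

**Step 3: the moving curve.** Apply §3 to E over L, and choose s as in Lemma 6. The curve E′_s over L has no complex multiplication, and its mod 5 representation is large. By (B) it is modular. By (C) and Lemma 1(b), V₃ is automorphic over K.

**Step 4: three congruences.** We apply Lemma 5 three times. The congruences come from Lemma 2, and Lemma 1(c) lets us change the prime between applications.

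1. Take ℓ = p. The representation $\overline V_{3p,p}\cong\overline V_{3,p}$ is $\mathcal F_{p,s}$, which is large by Lemma 6. Hence V₃ₚ is automorphic.
2. Take ℓ = 3. The representation $\overline V_{p,3}\cong\overline V_{3p,3}$ is $\mathcal F_{3,s}$, which is large by Lemma 6. Hence Vₚ is automorphic.
3. Take ℓ = p. The representation $\overline V_{1,p}\cong\overline V_{p,p}$ is dual to E_s[p], which is large by Step 2. Hence V₁ is automorphic.

**Step 5: descent.** The representation $H^1(E,\overline{\mathbf Q}_p)|_{G_K}$ is a quadratic twist of $V_{1,p}$, so it is automorphic. It is irreducible by Step 2. Since K/F is abelian, (C) shows that $H^1(E,\overline{\mathbf Q}_p)$ is automorphic over F. Thus E is modular. ∎

The hypothesis ζ₅ ∉ F, which is automatic for totally real F, was used only to apply (B).

## References

- **[ACC]** P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, *Potential automorphy over CM fields*, Ann. of Math. 197 (2023).
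- **[AKT]** P. Allen, C. Khare, J. Thorne, *Modularity of GL₂(𝐅ₚ)-representations over CM fields*, arXiv:1910.12986.
- **[BCDT]** C. Breuil, B. Conrad, F. Diamond, R. Taylor, *On the modularity of elliptic curves over Q: wild 3-adic exercises*, J. Amer. Math. Soc. 14 (2001).
- **[BCGP]** G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Abelian surfaces over totally real fields are potentially modular*, Publ. Math. IHÉS 134 (2021).
- **[BLR]** S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron Models*, Springer, 1990.
- **[Bo]** J. Box, *Elliptic curves over totally real quartic fields not containing √5 are modular*, Trans. Amer. Math. Soc. 375 (2022).
- **[CN]** A. Caraiani, J. Newton, *On the modularity of elliptic curves over imaginary quadratic fields*, arXiv:2301.10509.
- **[Da]** H. Darmon, *Rigid local systems, Hilbert modular forms, and Fermat's last theorem*, Duke Math. J. 102 (2000).
- **[DM]** P. Deligne, D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969).
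- **[DNS]** M. Derickx, F. Najman, S. Siksek, *Elliptic curves over totally real cubic fields are modular*, Algebra Number Theory 14 (2020).
- **[DT]** A. Dotto, J. Thorne, *On the modularity of residually reducible Galois representations of rank 2*, arXiv:2610.41764.
- **[El]** J. Ellenberg, *Endomorphism algebras of Jacobians*, Adv. Math. 162 (2001).
- **[FLR]** J. Fernández, J-C. Lario, A. Rio, *Octahedral Galois representations arising from Q-curves of degree 2*, arXiv preprint, June 2001.
- **[FLS]** N. Freitas, B. Le Hung, S. Siksek, *Elliptic curves over real quadratic fields are modular*, Invent. Math. 201 (2015).
- **[Ge]** D. Geraghty, *Modularity lifting theorems for ordinary Galois representations*, Math. Ann. 373 (2019).
- **[Kn]** F. Knudsen, *The projectivity of the moduli space of stable curves, III*, Math. Scand. 52 (1983).
- **[NT]** J. Newton, J. Thorne, *Symmetric power functoriality for Hilbert modular forms*, arXiv:2212.03595.
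- **[Se1]** J-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972).
- **[Se2]** J-P. Serre, *Topics in Galois Theory*, Jones and Bartlett, 1992.
- **[Th]** J. Thorne, *Elliptic curves over Q∞ are modular*, J. Eur. Math. Soc. 21 (2019).
- **[TW]** R. Taylor, A. Wiles, *Ring-theoretic properties of certain Hecke algebras*, Ann. of Math. 141 (1995).
- **[Va]** I. Varma, *Local-global compatibility for regular algebraic cuspidal automorphic representations when ℓ ≠ p*, Forum Math. Sigma 12 (2024).
- **[W]** A. Wiles, *Modular elliptic curves and Fermat's Last Theorem*, Ann. of Math. 141 (1995).
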